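\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\fre}{{\mathfrak{e}}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\supp}{supp}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{definition}{Definition}

\begin{document}
\title{Regularity and the Gross--Neveu Crystal}
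\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the minimizers of the mean-field free energy of one-dimensional Dirac fermions, at every
temperature and chemical potential, among static condensates of arbitrary shape and period. In the
massless Gross--Neveu model, for instance, the minimizer is unique up to symmetry and is either a
constant or a Jacobi sine. Minimizing sequences are regular in the sense of potential theory, and
as a result they converge to the crystal in Ces\`aro mean.
\end{abstract}

\maketitle

\section{Introduction and Background}\label{s1}

The subject of this paper is the Dirac operator
\begin{equation}\label{1.1}
H=\begin{pmatrix}-i\,d/dx&\Delta(x)\\ \overline{\Delta(x)}&i\,d/dx\end{pmatrix}
\end{equation}
and the problem of choosing $\Delta$ so that fermions governed by $H$ have the least free energy
(see \cite{GN,STU1,BC} for the physics). By a \emph{field} we mean a periodic function
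$\Delta\in L^2_{\rm loc}(\bbR)$. Its period, $L$, is arbitrary, and $\av{\,\cdot\,}$ is the average over a
period. If $M(z)$ is the monodromy matrix of $H\psi=z\psi$, the Lyapunov exponent $\gamma(z)$ is $L^{-1}$
times the logarithm of the spectral radius of $M(z)$. Given a temperature $T\geq0$ and a chemical
potential $\mu$, let
\begin{equation}\label{1.2}
F_\mu[\Delta]=\lim_{\Lambda\to\infty}\biggl\{\frac\pi2\log(2\Lambda)\,\av{\abs\Delta^2}
-\pi^2T\sum_{\abs\omega<\Lambda}\bigl[\gamma(\mu+i\omega)-\abs\omega\bigr]\biggr\}.
\end{equation}
Here $\omega$ runs over the odd multiples of $\pi T$, and $T\sum$ means $\int d\omega/2\pi$ if $T=0$.
We will see that the limit exists in $(-\infty,\infty]$. The sum is the logarithm of the fermion
determinant per unit length, and $\pi^{-2}F_\mu$ is the usual renormalized grand potential, measured from
that of the free gas, in units where the vacuum mass is $1$.

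We take $\mu\geq 0$ and study three models:
\begin{enumerate}
\item[(A)] $\Delta$ is real and $\calF=F_\mu-h\av\Delta$ with $h\geq0$. This is the Gross--Neveu model
with infinitely many flavors \cite{GN}, massless if $h=0$ and massive if $h>0$. For $h=0$, it is also the
continuum Peierls model of polyacetylene \cite{TLM}.
\item[(B)] $\Delta$ is complex and $\calF=F_\mu$. This is the chiral Gross--Neveu model.
\item[(C)] $\Delta$ is complex and $\calF=\frac12(F_\mu+F_{-\mu})$. This is a one-dimensional
superconductor in a Zeeman field $\mu$ \cite{MN}.
\end{enumerate}
In (B) and (C), we set $h=0$.

Our aim is to minimize $\calF$. For a long time, the phase diagram of the Gross--Neveu model was computed
with constant fields only \cite{Wolff}. Sch\"on--Thies \cite{ST} for (B), and Thies--Urlichs \cite{TU}
for (A), found that periodic fields can do better. Exact solutions of the Euler--Lagrange equation,
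and phase diagrams based on them, are in \cite{Th,STU1,STU2,BDT}, with precursors in condensed matter
physics \cite{BGK,MF,MN}. Each of the proposed ground states, $\Delta_\fre$, is labeled by its spectrum,
$\fre$, which has one of three types:
\begin{enumerate}
\item[(i)] $\fre=\bbR$, and $\Delta_\fre=0$.
\item[(ii)] $\fre$ has one gap, $(c-\beta,c+\beta)$, and $\Delta_\fre(x)=\beta e^{2icx}$.
\item[(iii)] The gaps of $\fre$ are $\pm(e_1,e_2)$ and $(-e_0,e_0)$, where $0\leq e_0<e_1<e_2$, and
$\Delta_\fre$ is the real periodic solution (unique up to translation) of
\begin{equation}\label{1.3}
\begin{gathered}
(\Delta')^2=\Pi(\Delta),\qquad \Delta''=\tfrac12\Pi'(\Delta),\\
\Pi(t)=\bigl[(t+e_0)^2-(e_1+e_2)^2\bigr]\bigl[(t-e_0)^2-(e_2-e_1)^2\bigr].
\end{gathered}
\end{equation}
\end{enumerate}
If $e_0=0$, the central gap is absent, and (iii) is the kink crystal
\[
\Delta_\fre(x)=(e_2-e_1)\sn\Bigl((e_1+e_2)x;\ \frac{e_2-e_1}{e_2+e_1}\Bigr).
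\]
We write $\calT_\fre$ for the set of translates of $\Delta_\fre$ multiplied by constants of modulus one
(by $\pm1$ in model (A)).

These fields are critical points within an ansatz, as the constants were before them. That nothing
else does better is supported by Ginzburg--Landau expansions and by numerical work \cite{BDT,dFW,BC}, but
we know of no proof. We will give one.

\begin{theorem}\label{T1.1}
In each of the three models, and for all values of the parameters, there is a set $\fre$ of type {\rm(i)},
{\rm(ii)}, or {\rm(iii)} with the following properties.
\begin{enumerate}
\item[(a)] $\calF[\Delta]\geq\calF[\Delta_\fre]$ for every field. The set, $\calM$, of minimizers is
$\calT_\fre$ if $h=0$, and consists of the translates of $\Delta_\fre$ if $h>0$.
\item[(b)] If $\Delta_n$ are fields with periods $L_n$ and $\calF[\Delta_n]\to\calF[\Delta_\fre]$, then for
every $\ell>0$,
\begin{equation}\label{1.4}
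\frac1{L_n}\int_0^{L_n}\biggl[\,\min_{\Theta\in\calM}\int_0^\ell
\abs{\Delta_n(x+t)-\Theta(t)}^2\,dt\biggr]dx\to0 .
\end{equation}
\item[(c)] In {\rm(A)} and {\rm(C)}, $\fre=-\fre$, and in type {\rm(iii)}, $e_0>0$ if and only if $h>0$.
In {\rm(B)}, $\fre$ has type {\rm(ii)} with $c=\mu$ if $T<e^{\gamma_E}/\pi$, and type {\rm(i)} otherwise.
Here $\gamma_E$ is Euler's constant.
\end{enumerate}
\end{theorem}

Since the period is free, periodicity is no real restriction. To make this explicit, put the
fermions on a ring of length $L$ with antiperiodic boundary conditions. The free energy density, $\calF_L$, is
then obtained by replacing the bracket in \eqref{1.2} by
\begin{equation}\label{1.5}
\frac1L\log\biggl|\frac{2+\tr M(z)}{2+2\cos Lz}\biggr|,\qquad z=\mu+i\omega .
\end{equation}

\begin{corollary}\label{C1.2}
As $L\to\infty$, the infimum of $\calF_L$ over all $L^2$ fields on the ring tends to $\calF[\Delta_\fre]$.
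Fields that come within $o(1)$ of the infimum obey \eqref{1.4}.
\end{corollary}

\begin{remarks}
1. The fields (i)--(iii) belong to the families over which $\calF$ is minimized in \cite{STU1,STU2,BDT}.
So the phase diagrams found there are those of the unrestricted problem. For example, when $T=h=0$ in (A),
type (iii) occurs for $\mu>2/\pi$ \cite{Th}.

\smallskip
2. In (C), the minimizer is real up to a constant phase. Thus a nonconstant ground state is always of
Larkin--Ovchinnikov type and never of Fulde--Ferrell type.

\smallskip
3. Our starting point is the static mean-field functional \eqref{1.2}. We do not address its derivation
from quantum field theory.
\end{remarks}

The strategy comes from Simon \cite{Sim}. He showed that a Jacobi matrix with essential spectrum $[-2,2]$
and $(a_1\cdots a_N)^{1/N}\to1$, that is, a regular one, has $N^{-1}\sum_{n\le N}[(a_n-1)^2+b_n^2]\to0$.
Regularity fixes the density of zeros, and with it the trace that gives the mean square of the coefficients.
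No slack is then left in an inequality between means, and this forces Ces\`aro convergence. He conjectured
that on any finite gap set, regularity implies Ces\`aro approach to the isospectral torus (the Ces\`aro--Nevai,
or CN, condition). This was proved by Kr\"uger \cite{Kru} when $\inf a_n>0$, and by
Eichinger--Luki\'c--Young \cite{ELY} in general. Regularity for Dirac operators is developed in \cite{EGL}.

Now \eqref{1.4} is a CN condition, and our main point is that \emph{minimizing the free energy forces
regularity}. In Section~\ref{s2}, we see that $F_\mu$ is linear in $\gamma$. In Section~\ref{s3}, an obstacle
problem produces a set $\fre$ and a sum rule in which the excess free energy measures the failure of
regularity on $\fre$. Section~\ref{s4} shows that $\fre$ has one of the three types. Section~\ref{s5}
passes from regularity to \eqref{1.4}, and Section~\ref{s6} assembles the proof.

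Two bodies of earlier work are close to ours. The use of spectral data as variables goes back to
Dashen--Hasslacher--Neveu \cite{DHN} for localized fields. Belokolos \cite{Bel} and
Brazovskii--Dzyaloshinskii--Krichever \cite{BDK,Kri} used it to obtain finite gap solutions of Peierls problems
for Schr\"odinger operators and Jacobi matrices. By a different method, Kennedy--Lieb \cite{KL} proved that a
half-filled Peierls chain is dimerized, and Gontier--Kouande--S\'er\'e \cite{GKS} treated that chain at
positive temperature. Half filling corresponds to $\mu=0$, where our minimizers are constant.

\section{Periodic Dirac Operators}\label{s2}

Here we collect the spectral theory we need; most of it is classical. Write $z=\lambda+iy$. For
$\Delta\in L^2_{\rm loc}$, periodic or not, $H\psi=z\psi$ reads
\begin{equation}\label{2.1}
\psi'=i\begin{pmatrix}z&-\Delta\\ \bar\Delta&-z\end{pmatrix}\psi,
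\end{equation}
and it implies
\begin{equation}\label{2.2}
(\abs{\psi_1}^2-\abs{\psi_2}^2)'=-2y(\abs{\psi_1}^2+\abs{\psi_2}^2).
\end{equation}
For $y>0$, let $\psi^\pm$ be the Weyl solutions, which are $L^2$ at $\pm\infty$ and unique up to constants.
The functions $s_+=\psi_2^+/\psi_1^+$ and $s_-=\psi_1^-/\psi_2^-$ are analytic in $z$, have modulus less than
$1$ by \eqref{2.2}, and obey
\begin{equation}\label{2.3}
s_+'=-2izs_++i\bar\Delta+i\Delta s_+^2,\qquad s_-'=2izs_--i\Delta-i\bar\Delta s_-^2 .
\end{equation}
Variation of constants on a unit interval shows that $s_\pm(x,iy)\to0$ as $y\to\infty$. Put
\[
g=\frac{1+s_+s_-}{1-s_+s_-},\qquad f_\pm=\frac{2s_\pm}{1-s_+s_-}.
\]
Then $\Real g>0$ and $g^2-f_+f_-=1$, and \eqref{2.3} gives the Eilenberger equations
\begin{equation}\label{2.4}
\begin{gathered}
g'=i(\bar\Delta f_--\Delta f_+),\\
f_+'=-2izf_++2i\bar\Delta g,\qquad f_-'=2izf_--2i\Delta g .
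\end{gathered}
\end{equation}

Now let $\Delta$ be a field. By Floquet theory (see \cite{GK}), $s_\pm$ are periodic in $x$, and the spectrum of $H$
is $\{\lambda\in\bbR:\abs{\tr M(\lambda)}\leq2\}$, a set without isolated points. The function $\gamma$ is continuous,
nonnegative, and subharmonic on $\bbC$, and even in $y$. It vanishes exactly on the spectrum and is harmonic
elsewhere. Define the measure $\rho$ by $\nabla^2\gamma=2\rho$, so that $\rho/\pi$ is the density of states.

\begin{proposition}\label{P2.1}
For any field and $y>0$, the functions $\gamma-y$ and $\partial_y\gamma$ are the Poisson integrals of
$\gamma|_\bbR$ and of $\rho$, respectively. Moreover,
\begin{gather}
\int_\bbR\gamma(\lambda)\,d\lambda=\frac\pi2\av{\abs\Delta^2},\label{2.5}\\
\av{\abs{s_+-\bar s_-}^2}\leq4\Bigl(\frac\gamma y-\partial_y\gamma\Bigr).\label{2.6}
\end{gather}
If $\Delta$ is real, then $\gamma$ is even on $\bbR$ and $\gamma(0)=\abs{\av\Delta}$.
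\end{proposition}

\begin{proof}
Let $k(z)=z-\av{\Delta s_+}$. The Floquet multipliers of $\psi^\pm$ are $e^{\pm ikL}$, so $\gamma=\Ima k$.
Divide \eqref{2.2} by $\abs{\psi_1}^2-\abs{\psi_2}^2$ and average to get, for either sign,
\begin{equation}\label{2.7}
\frac\gamma y=\biggl\langle\frac{1+\abs{s_\pm}^2}{1-\abs{s_\pm}^2}\biggr\rangle\geq1 .
\end{equation}
By \eqref{2.3},
\[
s_+(x,iy)=-i\int_0^\infty e^{-2yt}(\bar\Delta+\Delta s_+^2)(x+t)\,dt .
\]
As $y\to\infty$, this shows first that $s_+\to0$ uniformly, and then that $2ys_+\to-i\bar\Delta$ in $L^2(0,L)$.
Hence $y(\gamma(iy)-y)\to\frac12\av{\abs\Delta^2}$. Since $\gamma-y$ is a nonnegative harmonic function,
continuous up to $\bbR$, it is the Poisson integral of its boundary values, and \eqref{2.5} holds.

From \eqref{2.3} and \eqref{2.4}, $(\frac12f_-\partial_zs_+)'=-i\Delta\partial_zs_+-i(g-1)$.
Averaging gives $dk/dz=\av g$. So $\partial_y\gamma=\av{\Real g}$ is positive and harmonic, and it tends to $1$
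as $y\to\infty$. It is therefore the Poisson integral of its boundary measure, which is $\rho$.

The mean of the two formulas \eqref{2.7}, less $\av{\Real g}$, is
\[
\frac\gamma y-\partial_y\gamma=\biggl\langle
\frac{(1-\abs{s_+s_-}^2)\,\abs{s_+-\bar s_-}^2}{(1-\abs{s_+}^2)(1-\abs{s_-}^2)\,\abs{1-s_+s_-}^2}\biggr\rangle .
\]
This is the Dirac form of an identity of Kotani \cite{Kot}, and it implies \eqref{2.6}.

If $\Delta$ is real and $\psi$ solves \eqref{2.1} at $z$, then $(\bar\psi_1,-\bar\psi_2)$ solves it at $-\bar z$,
so $\gamma$ is even. At $z=0$, the coefficient matrix is $\Delta$ times a constant matrix with eigenvalues
$\pm1$, so $\gamma(0)=\abs{\av\Delta}$.
\end{proof}

Let $\Psi=\Gamma'/\Gamma$, and for $y\geq 0$, define
\[
W_0(z)=i\log(4\pi T)+i\Psi\Bigl(\frac12-\frac{iz}{2\pi T}\Bigr),
\]
with $W_0(z)=i\log(-2iz)$ if $T=0$. Put $W(z)=W_0(z-\mu)$ in (B), and
$W(z)=\frac12[W_0(z-\mu)+W_0(z+\mu)]$ in (A) and (C). On $\bbR$, write $W=\eta+iw$. Then
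$w\in L^2_{\rm loc}$, $w(\lambda)=\log\abs{2\lambda}+o(1)$ at infinity, and $\Ima W$ is the Poisson integral
of $w$. Also,
\begin{equation}\label{2.8}
\Real W_0(\lambda)=\frac\pi2\tanh\frac\lambda{2T},
\end{equation}
which for $T=0$ means $\frac\pi2\operatorname{sgn}\lambda$.

\begin{proposition}\label{P2.2}
In all three models,
\begin{equation}\label{2.9}
\calF[\Delta]=\int_\bbR\gamma(\lambda)w(\lambda)\,d\lambda-h\av\Delta .
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{P2.1}, the expression in braces in \eqref{1.2} is
$\int\gamma(\lambda)w_\Lambda(\lambda-\mu)\,d\lambda$, where
\begin{equation}\label{2.10}
w_\Lambda(\lambda)=\log(2\Lambda)-2\pi T\sum_{0<\omega<\Lambda}\frac\omega{\lambda^2+\omega^2}.
\end{equation}
The series for $\Psi$ (or integration, if $T=0$) gives $w_\Lambda\to\Ima W_0$. The difference
$w_\Lambda(\lambda)-w_\Lambda(1)$ has a fixed sign and is monotone in $\Lambda$ on each of the sets $\abs\lambda<1$ and
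$\abs\lambda>1$, so we can take the limit under the integral. In (A), use that $\gamma$ is even.
\end{proof}

Finally, we characterize the crystals. Let $\fre$ be of type (i)--(iii), with $N$ gaps, and let $R$ be the monic
polynomial of degree $2N$ that vanishes at their ends. Let $\gamma_\fre$ be the Lyapunov exponent of $\Delta_\fre$.

\begin{lemma}\label{L2.3}
Let $\Delta\in L^2_{\rm loc}$, with $\Delta$ real if $N=3$. Suppose \eqref{2.4} has a solution
$(\hat g,\hat f_+,\hat f_-)$ that is polynomial in $z$, where $\hat g$ is real and monic of degree $N$
{\rm(}and odd if $N=3${\rm)}, $\deg\hat f_\pm<N$, and
\begin{equation}\label{2.11}
\hat g^2-\hat f_+\hat f_-=R .
\end{equation}
Then $\Delta$ is a unimodular constant times a translate of $\Delta_\fre$.

Conversely, the spectrum for $\Delta_\fre$ is $\fre$, and if $\Delta_\fre$ is real, then
$\av{\Delta_\fre}=\gamma_\fre(0)$.
\end{lemma}

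\begin{proof}
We compare powers of $z$ in \eqref{2.4} and \eqref{2.11}. If $N=0$, we get $\Delta=0$. Otherwise, the
coefficients of $z^{N-1}$ in $\hat f_-$ and $\hat f_+$ are $\Delta$ and $\bar\Delta$. All coefficients are
locally absolutely continuous in $x$, which justifies the derivatives below.

If $N=1$, then $\hat g=z-c$, $\abs\Delta=\beta$, and $\Delta'=2ic\Delta$.

If $N=3$, write $\hat g=z^3+pz$ and $R=z^6-S_1z^4+S_2z^2-S_3$. By \eqref{2.4},
\[
\hat f_\pm=\Delta z^2\pm\tfrac i2\Delta'z+q,\qquad q=p\Delta-\tfrac14\Delta'',\qquad q'=0,
\]
and \eqref{2.11} says
\[
2p=\Delta^2-S_1,\qquad p^2-2q\Delta-\tfrac14(\Delta')^2=S_2,\qquad q^2=S_3 .
\]
After changing the sign of $\Delta$ if necessary, $q=-e_0e_1e_2$. These equations are then \eqref{1.3}, because
$\Pi(t)=(t^2-S_1)^2-8qt-4S_2$. The four zeros of $\Pi$ are real and simple. A solution that does not lie between
the middle two blows up at a finite $x$. Thus $\Delta$ is a translate of $\Delta_\fre$.

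If $N=2$, we find $\hat g=z^2+p$, $\hat f_-=\Delta z-\frac i2\Delta'$, $\hat f_+=\bar\Delta z+\frac i2\bar\Delta'$,
$\Delta''=4p\Delta$, and $\Ima(\bar\Delta\Delta')=0$. So $\Real\Delta$ and $\Ima\Delta$ solve the same real linear
equation and have zero Wronskian, and $\Delta$ is real up to a constant phase. Remove the phase and multiply the
three polynomials by $z$. The previous computation now applies with $e_0=0$.

For the converse, the same formulas give a periodic solution of \eqref{2.4} and \eqref{2.11} when
$\Delta=\Delta_\fre$. Let
\[
\Xi=\begin{pmatrix}\hat g&-\hat f_-\\ \hat f_+&-\hat g\end{pmatrix}.
\]
By \eqref{2.4}, $\Xi$ maps solutions of \eqref{2.1} to solutions, so $\Xi|_{x=0}$ commutes with $M$. For real
$\lambda$, we have $M\in SU(1,1)$ and $i\Xi\in\mathfrak{su}(1,1)$. Hence, when $R(\lambda)\neq0$,
$M=\alpha+i\alpha_1\Xi$ with $\alpha,\alpha_1$ real and $\alpha^2+\alpha_1^2R=1$. Thus $\abs{\tr M}\leq2$ where
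$R>0$, and $\abs{\tr M}\geq2$ where $R<0$, with equality only at isolated points. So the spectrum is $\fre$.

By Proposition~\ref{P2.1}, it remains to check the sign of $\av{\Delta_\fre}$ when $N=3$. This mean is continuous
on the connected set $0<e_0<e_1<e_2$, and it is nonzero there because $0\notin\fre$. It is positive when
$e_2-e_1<e_0$, since $\Delta_\fre\geq e_0-(e_2-e_1)$.
\end{proof}

\section{A Sum Rule}\label{s3}

The integral in \eqref{2.9} is linear in $\gamma$, and so are the constraints $\gamma\geq0$ and $\rho\geq0$.
In this section, we construct Lagrange multipliers, $v$ and $u$, for these constraints. They are analogs of the
equilibrium measure in an external field and its effective potential, with $\calF$ in the role of the
Mhaskar--Saff functional; see \cite[Ch.~IV]{SaT}.

If $b\in L^1(\bbR)$ has compact support, we also write $b(z)$ for its Poisson extension, taken even in $y$.
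Let $D=(-d^2/d\lambda^2)^{1/2}$. As distributions, $Db=-\partial_yb(\cdot+i0)$, and $-\nabla^2b$ is $2Db$ placed on
the real axis. Off the support of $b$,
\begin{equation}\label{3.1}
Db(\lambda)=-\frac1\pi\int\frac{b(t)}{(t-\lambda)^2}\,dt .
\end{equation}

\begin{lemma}\label{L3.1}
In models {\rm(A)} and {\rm(C)}, there are $a>0$, an even function $u\colon\bbR\to[0,\infty]$, and an even positive
measure $v$ without atoms so that
\begin{enumerate}
\item[(a)] $u=0$ outside $[-a,a]$, and $u(\lambda)+\frac h\pi\log\abs\lambda$ extends continuously to $\bbR$;
\item[(b)] $Du=v+h\delta_0-w\,d\lambda$;
\item[(c)] $u=0$ on $\fre:=\supp v$;
\item[(d)] outside $[-a,a]$, $v$ has a density that is at least $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first build a barrier. The finite measure $m=\max(-w,0)\,d\lambda+h\delta_0$ has compact support. Let
$\chi\geq 0$ be a smooth cutoff equal to $1$ near that support, and let
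\[
V(\lambda)=\frac1\pi\int\log\frac K{\abs{\lambda-t}}\,dm(t),
\]
with $K$ so large that $b_0=\chi V\geq0$. The Hilbert transform of $V'$ is $m$, and $((\chi-1)V)'$ is in the Sobolev
space $H^1(\bbR)$. Hence $Db_0-m$ is a bounded function, say of modulus at most $K_0$.

Next, let $b_1=K_1a^{-2}(a^2-\lambda^2)_+^{3/2}$. On $[-a,a]$, one has $Db_1=\frac32K_1(1-2\lambda^2/a^2)$. With
\eqref{3.1}, this shows that $Db_1\geq\frac34K_1$ for $\abs\lambda\leq a/2$ and that $\abs{Db_1}\leq\frac32K_1$ everywhere.
Take $K_1=\frac43(K_0+1)$. Then take $a$ so large that $\supp\chi\subset(-a,a)$ and $w\geq K_0+\frac32K_1+1$ for
$\abs\lambda\geq a/2$. The function $b=b_0+b_1\geq0$ is supported in $[-a,a]$, and
\begin{equation}\label{3.2}
w-h\delta_0+Db\geq1,
\end{equation}
the left side being a locally bounded function.

Let $\Omega=\bbC\setminus\{\lambda\in\bbR:\abs\lambda\geq2a\}$, and let $\varphi$ be the Green potential in $\Omega$ with
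$-\nabla^2\varphi=2(w\,d\lambda-h\delta_0)$. It tends to $0$ at $\partial\Omega\cup\{\infty\}$ and is continuous, apart
from a singularity $\frac h\pi\log\abs z$ at $0$. By \eqref{3.2}, $\varphi+b$ is superharmonic in $\Omega$. It has zero
boundary values, so it majorizes the continuous function $\varphi^+=\max(\varphi,0)$.

Let $U$ be the least superharmonic majorant of $\varphi^+$ in $\Omega$. We use the standard fact that the least
superharmonic majorant of a bounded continuous function is continuous, and is harmonic wherever it exceeds that
function \cite[Ch.~8]{HKM}. Our $U$ is even in $\lambda$ and in $y$. Since $\varphi^+$ is subharmonic off $\bbR$,
Poisson modification shows that $U$ is harmonic off $\bbR$.

Put $u=U-\varphi$. Then $0\leq u\leq b$, so (a) holds and $u$ is the Poisson extension of its values on $\bbR$.
Define $v$ by (b). On $(-2a,2a)$, we have $2v=-\nabla^2U$, a positive measure, which has no atoms because $U$ is
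finite. Outside $[-a,a]$, \eqref{3.1} gives $Du\geq Db$, so \eqref{3.2} implies (d). In particular, $U\not\equiv0$,
and so $U>0$. On $\Omega\cap\supp v$, we therefore have $U=\varphi^+=\varphi$, which proves (c).
\end{proof}

In model (B), we take the $u$, $v$, and $\fre$ belonging to $\mu=h=0$ and translate them by $\mu$.
Properties (a)--(d) then hold with a larger $a$.

\begin{theorem}\label{T3.2}
For every field,
\begin{equation}\label{3.3}
\calF[\Delta]+\int u\,d\lambda=\int\gamma\,dv+\int u\,d\rho+h\bigl(\gamma(0)-\av\Delta\bigr),
\end{equation}
and each term on the right is nonnegative.
\end{theorem}

\begin{proof}
$Du$ is a finite signed measure whose density is $O(\lambda^{-2})$ at infinity. By Proposition~\ref{P2.1} and the
symmetry of the Poisson kernel,
\begin{align*}
\int[\gamma(\lambda+iy)-y]\,d(Du)(\lambda)&=\int u(\lambda)[1-\partial_y\gamma(\lambda+iy)]\,d\lambda\\
&=\int u\,d\lambda-\int u(\lambda+iy)\,d\rho(\lambda).
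\end{align*}
Let $y\downarrow0$. On the left, the integrand tends to $\gamma$ locally uniformly and in $L^1(\bbR)$. On the right,
$u(\lambda+iy)$ is at most a constant times $(1+\lambda^2)^{-1}(1+\log^+\abs\lambda^{-1})$. This is
$\rho$-integrable, because $\rho$ has a finite Poisson integral and the subharmonic function $\gamma$ is finite at $0$.
Thus
\[
\int\gamma\,d(Du)=\int u\,d\lambda-\int u\,d\rho .
\]
Now use Lemma~\ref{L3.1}(b) and \eqref{2.9}. The last term of \eqref{3.3} occurs only for real fields, where it is
nonnegative by Proposition~\ref{P2.1}.
\end{proof}

\section{Counting the Gaps}\label{s4}

So far, $\fre$ could have infinitely many gaps. We now use the form of the Fermi function \eqref{2.8} to show:

\begin{proposition}\label{P4.1}
In {\rm(A)} and {\rm(C)}, $\fre$ is a symmetric set of type {\rm(i)}, {\rm(ii)}, or {\rm(iii)}. If $h>0$, then
$0\notin\fre$. If $h=0$, there are at most two gaps, and if $h=\mu=0$, there is at most one.
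In all cases, $u$ has only isolated zeros in the gaps, and $v$ has a density that is positive a.e.\ on $\fre$.
\end{proposition}

Write $Q[s,t]=(Q(s)-Q(t))/(s-t)$. Recall that a Herglotz function is an analytic map of the upper half-plane to itself.
If such a $Q$ is analytic and real near the real points $s\neq t$, then the Schwarz inequality in its integral
representation gives Loewner's inequality,
\begin{equation}\label{4.1}
Q[s,t]^2\leq Q'(s)Q'(t).
\end{equation}

\begin{lemma}\label{L4.2}
Let $T>0$, let $n(s)=\eta(\sqrt s)/\sqrt s$ with $\eta$ as in {\rm(A)}, and let
\[
A(s)=\int\frac{d\nu(t)}{t^2-s},
\]
where $\nu\neq0$ is an even positive measure with $\int(1+t^2)^{-1}d\nu<\infty$. There is at most one $s>0$ with
$\sqrt s\notin\supp\nu$ and
\begin{equation}\label{4.2}
A(s)=n(s),\qquad A'(s)\leq n'(s).
\end{equation}
If there is one, then $\mu\neq0$, and either $0\in\supp\nu$ or $A(0)>n(0)$.
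\end{lemma}

\begin{proof}
Let $\Phi(s)=\cosh(\sqrt s/T)$ and $\kappa=\cosh(\mu/T)$. By \eqref{2.8},
\begin{equation}\label{4.3}
n=\frac{\pi T\,\Phi'}{\Phi+\kappa}.
\end{equation}
$\Phi$ is entire of order $\frac12$ with only negative zeros, and hence so are $\Phi'$ and $\Phi''$. By their product
expansions, $\Phi'$ and $\Phi''$ are positive and strictly log-concave on $[0,\infty)$, and $-\Phi'/\Phi$ is Herglotz.
Therefore
\[
Q=\frac\Phi{\Phi'}-\frac{\pi T}A
\]
is Herglotz. By \eqref{4.3}, $Q+\kappa/\Phi'=\pi T(n^{-1}-A^{-1})$. So where \eqref{4.2} holds,
\[
Q=-\frac\kappa{\Phi'},\qquad 0<Q'\leq\frac{\kappa\Phi''}{(\Phi')^2}.
\]
If this happened at two points $s<t$, then \eqref{4.1} would give $\Phi'[s,t]^2\leq\Phi''(s)\Phi''(t)$. But by Jensen's
inequality and strict log-concavity,
\[
\Phi'[s,t]\geq\exp\biggl(\frac1{t-s}\int_s^t\log\Phi''\biggr)>\sqrt{\Phi''(s)\Phi''(t)} .
\]
This proves the first assertion.

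Now let $s$ obey \eqref{4.2}, so that $n'(s)\geq A'(s)>0$. This excludes $\mu=0$, since $\tanh x/x$ is decreasing for $x>0$.
By \eqref{4.3},
\[
(\log n)''=(\log\Phi')''-\frac{n'}{\pi T},
\]
which is negative wherever $n'\geq0$. It follows that $(\log n)'$ is positive and strictly decreasing on $[0,s]$. So, with
$X=n(s)/n(0)$,
\begin{equation}\label{4.4}
\frac{sn'(s)}{n(s)}<\log X\leq X-1 .
\end{equation}
Suppose $0\notin\supp\nu$ and $A(0)\leq n(0)$. The Schwarz inequality gives
\[
A(s)^2\leq\int\frac{d\nu}{t^2}\int\frac{t^2\,d\nu}{(t^2-s)^2}=A(0)\bigl(A(s)+sA'(s)\bigr).
\]
By \eqref{4.2}, this implies $X\leq1+sn'(s)/n(s)$, contrary to \eqref{4.4}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P4.1}]
By Lemma~\ref{L3.1}, $\fre$ is symmetric, has no isolated points, and has all its gaps in $[-a,a]$.
If $h>0$, then $u(0)=\infty$, so $0\notin\fre$. For $y>0$, let
\[
C(z)=W(z)+\partial_\lambda u(z)-i\partial_yu(z).
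\]
This function is analytic and is purely imaginary on the imaginary axis. Its imaginary part is the Poisson integral of
$w+Du=v+h\delta_0$. Hence
\[
C(z)=zA(z^2),
\]
where $A$ is as in Lemma~\ref{L4.2} with $\nu=(v+h\delta_0)/\pi$. Off $\supp\nu$, $C$ is real analytic on $\bbR$, $C'>0$,
and
\begin{equation}\label{4.5}
u'=C-\eta
\end{equation}
(except at $\pm\mu$ if $T=0$). The right side cannot vanish on an interval: $\eta$ is locally constant if $T=0$, and its
continuation has poles in the upper half-plane if $T>0$. So the zeros of $u$ in the gaps are isolated. Since $u$ vanishes
at the ends of each gap, it attains an interior maximum in each, apart from the gap containing $0$ when $h>0$.

If $T=0$, then $u''=C'>0$ away from $\pm\mu$, so these maxima can occur only at $\pm\mu$. The claims about the gaps follow.

If $T>0$, then by \eqref{4.5}, a maximum at $\lambda>0$ gives \eqref{4.2} with $s=\lambda^2$. By Lemma~\ref{L4.2}, there
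is at most one such $\lambda$, and there is none if $\mu=0$. So at most one gap lies in $(0,\infty)$, and none does if
$\mu=0$. Suppose that one does, that $h=0$, and that there is also a gap containing $0$. The maximum in the central gap
must then be at $0$, so $A(0)-n(0)=u''(0)\leq0$. This contradicts the last part of Lemma~\ref{L4.2}.

Finally, $u=0$ on $\fre$, so by the reflection principle, $Du$ is real analytic in the interior of $\fre$. So is $w$.
(If $T=0$, the points $\pm\mu$ are not interior, since $w\to-\infty$ there while $v\geq0$.) Thus $v$ has a real analytic
density on each component of the interior, and it is not identically zero there because $\fre=\supp v$.
\end{proof}

\section{Regular Sequences and the CN Condition}\label{s5}

Let $\fre$ be of type (i)--(iii). In this section, we prove the version of Simon's theorem that we need.
It allows spectrum in the gaps of $\fre$ and assumes no pointwise bound on the fields.

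\begin{definition}
A sequence of fields, $\Delta_n$, with Lyapunov exponents $\gamma_n$, is \emph{regular} for $\fre$ if
$\gamma_n\to\gamma_\fre$ locally uniformly in the upper half-plane and $\int_\bbR\gamma_n\to\int_\bbR\gamma_\fre$.
\end{definition}

\begin{theorem}\label{T5.1}
Let $\Delta_n$ be regular for $\fre$, and real if $\fre$ has three gaps. Then \eqref{1.4} holds with $\calT_\fre$ in place of
$\calM$, where for real fields only the phases $\pm1$ are needed. If the fields are real and
$\liminf\av{\Delta_n}\geq\av{\Delta_\fre}>0$, then the translates of $\Delta_\fre$ suffice.
\end{theorem}

\begin{remark}
As in \cite{Sim}, regularity is used twice: it removes the slack from an inequality between means, here \eqref{2.6},
and it fixes the mean square of the coefficients through a trace formula, here \eqref{2.5}. The use of Kotani's
identity for the first purpose follows Kr\"uger \cite{Kru}.
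\end{remark}

\begin{proof}
It is enough to show that every subsequence has a further subsequence along which the conclusion holds.
Let $\Theta_n=\Delta_n(\cdot+X_n)$, with $X_n$ uniformly distributed over a period. By \eqref{2.5} and regularity,
for every bounded interval $I$,
\begin{equation}\label{5.1}
\mathbb E\int_I\abs{\Theta_n}^2\to\abs I\,\av{\abs{\Delta_\fre}^2}.
\end{equation}
So the joint laws of the primitive $x\mapsto\int_0^x\Theta_n$ and of the norms $\norm{\Theta_n}_{L^2(-j,j)}$, $j\geq1$, are
tight on $C(\bbR)\times\bbR^{\mathbb N}$. By the theorems of Prokhorov and Skorokhod, we may pass to a subsequence and assume
that, almost surely, $\Theta_n\to\Theta$ weakly in $L^2_{\rm loc}$. The law of $\Theta$ is translation invariant, and
$\Theta$ is real if the $\Delta_n$ are.

Under this convergence, solutions of \eqref{2.1} with convergent initial values converge locally uniformly, by Gronwall's
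inequality and the Arzel\`a--Ascoli theorem. A limit of solutions with $\abs{\psi_2}\leq\abs{\psi_1}$ has the same
property, and so is $L^2$ at $+\infty$ by \eqref{2.2}. Hence $s_+(x,z)$ converges, and similarly so does $s_-(x,z)$.
From now on, $s_\pm$, $g$, and $f_\pm$ refer to $\Theta$. By \eqref{2.6}, the formula $\partial_y\gamma=\av{\Real g}$,
and Fatou's lemma, we have for each $x$,
\begin{equation}\label{5.2}
\mathbb E\,\abs{s_+-\bar s_-}^2\leq4\Bigl(\frac{\gamma_\fre}y-\partial_y\gamma_\fre\Bigr),\qquad
\mathbb E\Real g\leq\partial_y\gamma_\fre .
\end{equation}
Let $y\downarrow0$. The first bound tends to $0$ in the interior of $\fre$, across which $\gamma_\fre$ has an odd harmonic
continuation. The second tends to $0$ locally uniformly in the gaps. Thus, almost surely and for every rational $x$,
the boundary values obey $s_+=\bar s_-$ a.e.\ on $\fre$, and the boundary measure of $\Real g$ has no mass in the gaps.

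Fix such a sample and such an $x$. For real $\theta$, let
\[
G_\theta=\frac{(1+e^{i\theta}s_+)(1+e^{-i\theta}s_-)}{1-s_+s_-}
=g+\tfrac12(e^{i\theta}f_++e^{-i\theta}f_-).
\]
Since
\[
\frac2{G_\theta}=\frac{1-e^{i\theta}s_+}{1+e^{i\theta}s_+}+\frac{1-e^{-i\theta}s_-}{1+e^{-i\theta}s_-},
\]
the function $iG_\theta$ is Herglotz. Its argument is $\pi/2$ a.e.\ on $\fre$. Because $G_\theta+G_{\theta+\pi}=2g$, its
measure has no mass in the gaps, so it is real and increasing on each of them. In the $j$th gap, its argument is therefore
$\pi$ to the left of some point $\xi_j$ of the closed gap, and $0$ to the right. A Herglotz function is determined up to a
positive factor by its boundary argument, and $G_\theta(iy)\to1$ as $y\to\infty$. So, as in Craig \cite{Cr},
\[
G_\theta(z)=\frac{\prod_{j=1}^N(z-\xi_j)}{\sqrt{R(z)}},\qquad\text{where }\sqrt{R(z)}\sim z^N .
\]

Taking linear combinations in $\theta$, we see that $\hat g=\sqrt R\,g$ is a real monic polynomial of degree $N$, and that
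$\hat f_\pm=\sqrt R\,f_\pm$ are polynomials of lower degree. By continuity, this holds for all $x$. If $\Theta$ is real,
then $g(-\bar z)=\overline{g(z)}$, so $\hat g$ is odd when $N=3$. By Lemma~\ref{L2.3}, $\Theta\in\calT_\fre$ almost surely.

The members of $\calT_\fre$ are uniformly bounded and all have the same mean square. So translation invariance gives
$\mathbb E\int_0^\ell\abs\Theta^2=\ell\av{\abs{\Delta_\fre}^2}$. By weak convergence and uniform integrability,
$\mathbb E\int_0^\ell\Theta_n\bar\Theta$ tends to the same number. Expanding the square and using \eqref{5.1},
\begin{equation}\label{5.3}
\mathbb E\int_0^\ell\abs{\Theta_n-\Theta}^2\to(1-2+1)\,\ell\av{\abs{\Delta_\fre}^2}=0 .
\end{equation}
The left side of \eqref{5.3} bounds the average in \eqref{1.4}.

For the last assertion, $\mathbb E\av\Theta=\mathbb E\int_0^1\Theta=\lim\av{\Delta_n}\geq\av{\Delta_\fre}$, while
$\av\Theta=\pm\av{\Delta_\fre}$ according to the phase of $\Theta$. So the phase is $+1$ almost surely.
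\end{proof}

\section{Minimizing Sequences}\label{s6}

We return to the set $\fre$ of Section~\ref{s3}. By Proposition~\ref{P4.1}, $\Delta_\fre$ is defined and is an admissible
field in the model at hand. By Lemma~\ref{L2.3}, $\gamma_\fre$ vanishes on $\fre$, the density of states of $\Delta_\fre$ is
supported on $\fre$, and the last term in \eqref{3.3} is zero. So the sum rule gives
\begin{equation}\label{6.1}
\min\calF=\calF[\Delta_\fre]=-\int u\,d\lambda .
\end{equation}
What remains is the following link with Section~\ref{s5}.

\begin{proposition}\label{P6.1}
If $\calF[\Delta_n]\to\calF[\Delta_\fre]$, then $\Delta_n$ is regular for $\fre$. If $h>0$, then also
$\liminf\av{\Delta_n}\geq\av{\Delta_\fre}>0$.
\end{proposition}

\begin{proof}
By \eqref{3.3} and \eqref{6.1},
\begin{equation}\label{6.2}
\int\gamma_n\,dv\to0,\qquad\int u\,d\rho_n\to0 .
\end{equation}
In particular, by Lemma~\ref{L3.1}(d),
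\begin{equation}\label{6.3}
\int_{\abs\lambda>a}\gamma_n\,d\lambda\to0 .
\end{equation}
Let $I_n=\int_\bbR\gamma_n$. Each horizontal line carries the same integral, $I_n$, of $\gamma_n-\abs y$. So the submean
inequality on a disk of radius $r$ gives $\gamma_n(\lambda)\leq r+I_n/r$, and hence $\sup_\bbR\gamma_n\leq2I_n^{1/2}$.
By \eqref{6.3}, $I_n\leq4aI_n^{1/2}+o(1)$. Therefore the $\gamma_n$ are uniformly bounded on $\bbR$.

Pass to a subsequence along which $\gamma_n|_\bbR$ has a weak-$*$ limit, $\zeta\geq 0$, in $L^\infty$. By \eqref{6.2} and
Proposition~\ref{P4.1}, $\zeta=0$ a.e.\ on $\fre$. Let $\gamma_\infty$ be $\abs y$ plus the Poisson extension of $\zeta$.
Then $\gamma_n\to\gamma_\infty$ locally uniformly off $\bbR$ and in $L^1_{\rm loc}(\bbC)$. So $\rho_n$ converges vaguely to
$\rho_\infty=\frac12\nabla^2\gamma_\infty$. This measure has no atoms, since $\gamma_\infty$ is locally bounded, and
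$\int u\,d\rho_\infty=0$ by \eqref{6.2}. As $u$ has only isolated zeros in the gaps, $\rho_\infty$ is supported on $\fre$.

Thus $\gamma_\infty-\gamma_\fre$ is a bounded harmonic function on $\bbC\setminus\fre$ that tends to $0$ at every interior
point of $\fre$. Only finitely many boundary points are left out, so it vanishes identically. Hence $\zeta=\gamma_\fre$, and
the whole sequence converges. With \eqref{6.3}, we get $I_n\to\int_\bbR\gamma_\fre$. This proves regularity.

Since $w$ is locally integrable and positive near infinity, $\liminf\int\gamma_nw\geq\int\gamma_\fre w$. If $h>0$, then
\eqref{2.9} gives $\liminf\av{\Delta_n}\geq\av{\Delta_\fre}=\gamma_\fre(0)$, which is positive because $0\notin\fre$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
Let $\calM$ be the set described in (a). Part (b) follows from Proposition~\ref{P6.1} and Theorem~\ref{T5.1}; three gaps occur
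only for $h>0$, where the fields are real. By \eqref{6.1} and symmetry, every member of $\calM$ is a minimizer. Conversely, if
$\Delta$ is a minimizer, apply the proof of Theorem~\ref{T5.1} to the constant sequence. The limit $\Theta$ is then a random
translate of $\Delta$, so $\Delta\in\calM$. This proves (a).

Part (c) is contained in Proposition~\ref{P4.1}, except for the value of the critical temperature. Let $h=0$. If $\fre=\bbR$,
then $u=0$, so $w\,d\lambda=v\geq0$. If $w\geq0$, then $\Delta=0$ is a minimizer by \eqref{2.9}, so $\fre=\bbR$ by (a).
Thus type (i) occurs exactly when $w\geq0$. In (B), \eqref{2.10} shows that
\[
\inf w=\log(4\pi T)+\Psi(\tfrac12)=\log(\pi T)-\gamma_E .\qedhere
\]
\end{proof}

\begin{remark}
One can see without elliptic integrals that type (iii) occurs. Take $T=h=0$ and $\mu\geq1$ in (A) or (C). Since $w<0$ near
$\mu$, type (i) is excluded. In type (ii), the gap would contain $\mu$, so $\beta>\mu$. But for such constant fields,
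\eqref{2.9} gives $\calF=\frac\pi2[\beta^2(\log\beta-\frac12)+\mu^2]$, which is strictly increasing in $\beta$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{C1.2}]
For $y>0$, we have $\tr M=2\cos kL$, so $\abs{2+\tr M}=e^{L\gamma}\abs{1+e^{ikL}}^2$. Since $\gamma\geq\abs y$,
\eqref{1.5} differs from $\gamma(\mu+i\omega)-\abs\omega$ by at most $4L^{-1}\abs{\log(1-e^{-L\abs\omega})}$. Summing over
$\omega$ gives
\[
\calF_L=\calF+O(L^{-2}),
\]
uniformly in the field.

For $t>0$, the field $t\Delta_\fre(tx)$ has Lyapunov exponent $t\gamma_\fre(\lambda/t)$. By \eqref{2.9}, its free energy tends
to $\calF[\Delta_\fre]$ as $t\to1$. We can choose $t=1+O(L^{-1})$ so that $L$ is one of its periods. Hence
$\inf\calF_L\to\calF[\Delta_\fre]$. Near-minimizers of $\calF_L$ therefore form a minimizing sequence for $\calF$, and
Theorem~\ref{T1.1}(b) applies.
\end{proof}

\end{document}
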